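# The Green currents of every Hénon-like map are laminar

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bianchi, Dinh and Rakhimov proved that the Green currents of a Hénon-like map are woven when the main dynamical degree dominates the others, and laminar if in addition they have bidegree $(1,1)$. We remove both hypotheses. We also prove the stronger property that no two plaques cross, in every bidegree, unless the two middle Lyapunov exponents both vanish. A degree gap on one side is enough to give this property for both currents. Finally, we show that the degree gap is necessary for the Hölder continuity of the super-potentials.

## 1. Introduction

### Setting

Let $k=p+q$ with $p,q\ge1$, and let $D=M\times N\subset\mathbb C^p\times\mathbb C^q$ be a product of bounded convex domains, with points $x=(z,w)$. A set is *horizontal* if its projection to $N$ is relatively compact, and *vertical* if its projection to $M$ is. The same words apply to currents through their supports.

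A *Hénon-like map* is a biholomorphism $f$ from a vertical open set $D_v\subset D$ onto a horizontal open set $D_h\subset D$ whose graph is closed in $D\times D$. Fix convex domains $M_0\Subset M_1\Subset M$ and $N_0\Subset N_1\Subset N$ with
$$D_v\subset M_0\times N,\qquad D_h\subset M\times N_0,$$
and put $D_1=M_1\times N_1$. The dynamical degrees are
$$d_l^+=\limsup_{n\to\infty}\Big(\sup_S\|(f^n)_*S\|_{M_1\times N}\Big)^{1/n}\qquad(0\le l\le p),$$
where $S$ runs over the horizontal positive closed currents of bidimension $(l,l)$ and mass $1$ in $D_1$. The degrees $d_l^-$, $0\le l\le q$, are defined in the same way with $f^{-1}$ and vertical currents. The degrees do not depend on $D_1$ [DNS].

The main degree $d=d_p^+=d_q^-$ is an integer, and all other degrees are at most $d$ [BDR1]. As in [DNS], **we always assume $d\ge2$**, that is, positive entropy. Dinh and Sibony [DS2] constructed a horizontal Green current $T^-$ of bidimension $(p,p)$, a vertical Green current $T^+$ of bidimension $(q,q)$, and a mixing measure $\mu=T^+\wedge T^-$. Let $\chi_1\ge\dots\ge\chi_k$ be the Lyapunov exponents of $\mu$.

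A current $T$ of bidimension $(l,l)$ is *woven* if $T=\int[Z]\,d\nu(Z)$, where the *plaques* $Z$ are $l$-dimensional complex submanifolds, not necessarily closed or connected. Two plaques are *compatible* if their intersection is open (possibly empty) in both. We say that $T$ is

- *laminar* if $\nu$ can be chosen so that $\nu\otimes\nu$-almost every pair is compatible [BDR2, Definition 5.1];
- *strongly laminar* if $\nu$ can be chosen to be carried by a family in which **every** pair is compatible.

The distinction matters in higher codimension. For example, almost every two lines in $\mathbb C^3$ are disjoint.

### Previous results

Laminarity in dimension two is due to Bedford–Lyubich–Smillie [BLS] for Hénon maps and to Dujardin [Du] for Hénon-like maps. In arbitrary dimension, Bianchi, Dinh and Rakhimov [BDR2, Theorem 1.1] assume
$$d>\max(d^+_{p-1},d^-_{q-1}).\tag{G}$$
They prove that $T^\pm$ have Hölder continuous super-potentials, that $\mu$ is a Monge–Ampère measure with Hölder potential, that $T^\pm$ are woven, and that a Green current of bidegree $(1,1)$ is laminar. More precisely, they use $d>d_{p-1}^+$ for the regularity of $T^+$ and for the geometry of $T^-$.

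Luo and Zhou [LZ], again under (G), refined the woven structure and proved equidistribution of saddle points. For regular polynomial automorphisms, and for Kähler automorphisms under cohomological hypotheses, the Green currents are likewise known to be woven, and laminar in bidegree $(1,1)$ [Di, DS3, dTD]. I know of no earlier general laminarity theorem for these currents in higher bidegree, and of no wovenness theorem for Hénon-like maps without a degree gap.

### New results

**Theorem A.** *For every Hénon-like map, in every dimension and bidegree, $T^+$ and $T^-$ are laminar, and in particular woven. More precisely, $T^-=\int[Z]\,d\nu(Z)$, where almost every two plaques are disjoint and almost every plaque $Z$ satisfies*
$$\sum_{n\ge0}\big(\operatorname{diam}f^{-n}(E)\big)^2<\infty\quad\text{for every compact }E\subset Z.\tag{1.1}$$

**Theorem B.** *For every Hénon-like map,*
$$\chi_p\ \ge\ \tfrac12\log\frac d{d^+_{p-1}}\ \ge\ 0\ \ge\ -\tfrac12\log\frac d{d^-_{q-1}}\ \ge\ \chi_{p+1}.\tag{1.2}$$
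*If $\chi_p>\chi_{p+1}$, then both $T^+$ and $T^-$ are strongly laminar. This is the case whenever*
$$d>\min(d^+_{p-1},d^-_{q-1}).$$
*Since $d_0^\pm\le1$, it is always the case when $p=1$ or $q=1$, hence for every Hénon-like map in dimension $k\le3$.*

Say that $T^+$ has *bounded super-potentials* if $\langle T^+,\Phi\rangle$ is bounded on the smooth real $(q,q)$-forms $\Phi$ on $D_1$ that are supported in $M_1\times\overline{N_0}$ and satisfy $dd^c\Phi\ge0$ and $\|\Phi\|+\|dd^c\Phi\|\le1$. Here $\|\cdot\|$ denotes mass, and $N_0$ is chosen so that $D_h$ is horizontal in $M\times N_0$.

**Theorem C.** *The following are equivalent:*

1. *$d>d_{p-1}^+$;*
2. *$T^+$ has Hölder continuous super-potentials in the sense of [BDR2];*
3. *$T^+$ has bounded super-potentials.*

The implication (1)⇒(2) is [BDR2, Theorem 4.1]. The converse is new.

Condition (G) can fail. Let $g$ be a Hénon map of degree $d$ on a large bidisc, and let $f(x,t)=(g(x),2t)$, $|t|<1$. The current $S=T_g^-\otimes\delta_0$ satisfies $f_*S=d\cdot S$, so $d_1^+=d_2^+=d$. The same holds for all small perturbations preserving $\{t=0\}$.

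I do not know whether $\chi_p=\chi_{p+1}=0$ can occur. It would force $p,q\ge2$ and $d=d^+_{p-1}=d^-_{q-1}$. In that case I prove laminarity but not strong laminarity.

### Method

The main tool is a Harnack inequality for horizontal currents (Proposition 2.1). Applied to the logarithm of the tangential Jacobian of $f^n$ along a plane, it bounds the ramification of the iterated plane by a telescoping sum. This replaces the argument by contradiction with the degree gap in [BDR2].

Plurisubharmonicity along families of currents comes from [DS2]. The use of decreasing suprema is modelled on the theory of polynomial-like maps [DS1], where an analogue of Theorem C is known. The passage from ramification to graphs follows [BLS, Di, dT1] and uses an idea of Sibony–Wong [SW]. On compact Kähler manifolds, bounds of the form (1.2) are due to de Thélin [dT2].

## 2. A Harnack inequality

Let $\omega=dd^c\|x\|^2$. Positive means strongly positive, although weak positivity suffices for the currents $dd^c\Phi$ below.

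Because the graph of $f$ is closed, $f:D_v\cap(M\times K)\to D$ is proper for every compact $K\subset N$. The same holds for the iterates, and symmetrically for $f^{-1}$. Thus $\mathcal L=d^{-1}f_*$ acts on horizontal currents, and its transpose $\mathcal L^*=d^{-1}f^*$ acts on vertical ones. Both commute with $\partial$ and $\bar\partial$. By compactness there is a constant $L$ such that
$$\log\big\|{\textstyle\bigwedge^s}(Df(x))^{\pm1}\big\|\le L\quad\text{whenever }x,f(x)\in\overline{D_1},\ 0\le s\le k.\tag{2.1}$$

We use the following results of [DS2] (see in particular Corollary 6.1 and Theorems 7.1 and 8.1 there). None of them requires a degree gap.

- **(F1)** A horizontal positive closed current $S$ of bidimension $(p,p)$ projects to a constant on $M$, called its *slice mass*. The same holds for a vertical positive closed current $R$ of bidimension $(q,q)$, projected to $N$. If $R$ is smooth, $\langle S,R\rangle$ is the product of the two slice masses. We call such currents *normalized* if the slice mass is $1$. The operators $\mathcal L,\mathcal L^*$ preserve slice masses.
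- **(F2)** If $S,R$ are normalized and smooth with bounded coefficients, then $\mathcal L^nS\to T^-$, $\mathcal L^{*n}R\to T^+$, and $\mathcal L^nS\wedge\mathcal L^{*n}R\to\mu$. Also $\mathcal LT^-=T^-$ and $\mathcal L^*T^+=T^+$.
- **(F3)** The probability measure $\mu$ is compactly supported, invariant, mixing, and has entropy $\log d$. In particular it has no atoms.

By invariance, $f^{-1}$ is defined near $\operatorname{supp}T^-$ and maps this set into itself. Replacing $f$ by $f^{-1}$ and exchanging $M$ and $N$ exchanges $T^+$ and $T^-$. So it suffices to prove Theorems A and B for $T^-$ and $\chi_p$.

Let $\mathcal R$ be the convex set of normalized smooth vertical forms on $D_1$. Let $\mathcal R_0$ be the set of normalized smooth vertical forms on $D$ supported in $\overline{M_0}\times N$. Then $\mathcal L^*\mathcal R\subset\mathcal R_0\subset\mathcal R$, the last inclusion being by restriction. A *reference form* is a normalized smooth vertical form on $D$, with bounded coefficients, supported in $K\times N$ for some compact $K\subset M_1$.

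For a real current $\Phi$ of bidimension $(p,p)$ on $M_1\times N$, supported in $M_1\times\overline{N_0}$, put
$$m(\Phi)=\sup_{R\in\mathcal R}\langle\Phi,R\rangle,\qquad m_0(\Phi)=\sup_{R\in\mathcal R_0}\langle\Phi,R\rangle .$$
Let $\mathcal P$ be the set of such currents with $dd^c\Phi\ge0$ and $m(\Phi)<\infty$. For $\Phi\in\mathcal P$ put $\delta(\Phi)=m(\Phi)-m_0(\Phi)\ge0$. Then $\mathcal L\mathcal P\subset\mathcal P$ and
$$m(\mathcal L\Phi)\le m_0(\Phi)=m(\Phi)-\delta(\Phi).\tag{2.2}$$

**Proposition 2.1.** *Let $R^\star$ be a reference form and let $K\subset M_1$ be compact. There is $C\geq1$ such that, for all $\Phi\in\mathcal P$,*
$$m(\Phi)-\langle\Phi,R^\star\rangle\le C\delta(\Phi),\qquad \|dd^c\Phi\|_{K\times N}\le C\delta(\Phi).$$

With $c=1/C$, the first inequality reads
$$m_0(\Phi)\le(1-c)\,m(\Phi)+c\,\langle\Phi,R^\star\rangle.\tag{2.3}$$

*Proof.* Choose a smooth function $\vartheta(z)\ge0$, compactly supported in $M_1$ and equal to $1$ on $K$. Choose a compact $K'\subset M_1$ such that $K'\times N$ contains the supports of $\vartheta$ and $R^\star$. To each $R\in\mathcal R_0$ we shall associate $\widetilde R\in\mathcal R$ such that
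$$m(\Phi)-\langle\Phi,\widetilde R\rangle\le C_1\big(m(\Phi)-\langle\Phi,R\rangle\big),\tag{2.4}$$
$$\widetilde R\ge c_1\omega^p\quad\text{on }K'\times N_1,\tag{2.5}$$
with $C_1,c_1>0$ independent of $R$ and $\Phi$.

*Step 1: averaging.* Consider the open set of affine automorphisms $h$ of $\mathbb C^k$ satisfying
$$h(\overline{M_0}\times\overline N)\subset M_1\times\mathbb C^q,\qquad h(\overline{M_0}\times\partial N)\cap(\mathbb C^p\times\overline{N_1})=\emptyset .$$
Let $\Omega$ be its component containing the identity. Extended by zero, $R$ is smooth and closed outside $\overline{M_0}\times\partial N$. Its pull-back $\mathbf R$ by $(h,x)\mapsto h^{-1}(x)$ is therefore a smooth positive closed form on $\Omega\times D_1$. The slices of $\mathbf R$ are the vertical forms $h_*R$. By Stokes' theorem their slice mass does not depend on $h$, so $h_*R\in\mathcal R$.

The smooth function $\phi(h)=\langle\Phi,h_*R\rangle$ is the push-forward of $\Phi\wedge\mathbf R$ to $\Omega$, and the projection is proper on the support. Hence $dd^c\phi$ is the push-forward of $dd^c\Phi\wedge\mathbf R\ge0$. So $m(\Phi)-\phi$ is nonnegative and superharmonic on the domain $\Omega$. By the weak Harnack inequality, its integral over a fixed compact set is at most a constant times its value at the identity. Thus (2.4) holds if $\widetilde R$ is the Lebesgue average of $h_*R$ over any fixed compact subset of $\Omega$ of positive measure.

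*Step 2: strict positivity.* Choose an open set $M'$ with $K'\subset M'\Subset M_1$, and $\varepsilon>0$ with $2\varepsilon<\operatorname{dist}(N_1,\partial N)$. Put
$$\mathcal T=\overline{M'}\times\overline{\mathbb B}(0,2\varepsilon),\qquad B_0(z,w)=(\eta z,w).$$
For small $\eta>0$, all maps $y\mapsto B_0y+t$ with $t\in\mathcal T$ belong to $\Omega$. Indeed, since $M_1$ is convex, the segment joining such a map to the identity satisfies the defining conditions. Taking $\eta$ small, and then a small closed ball $\mathcal B\subset GL_k(\mathbb C)$ about $B_0$, we arrange that:

- $y\mapsto By+t$ belongs to $\Omega$ for all $(B,t)\in\mathcal B\times\mathcal T$;
- $x-By\in\mathcal T$ for all $B\in\mathcal B$, $x=(z,w)\in K'\times N_1$ and $y\in Y_w:=\overline{M_0}\times\mathbb B(w,\varepsilon)$.

Define $\widetilde R$ by averaging over $\mathcal B\times\mathcal T$. The substitution $t=x-By$ gives
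$$\widetilde R(x)\ge c_2\,\mathcal M\alpha,\qquad\text{where }\ \alpha=\int_{Y_w}R(y)\,dy,\quad \mathcal M\alpha=\int_{\mathcal B}B_*\alpha\,dB .$$
Here $\alpha$ is a positive $(p,p)$-covector. Since $R$ has slice mass $1$, the restriction of $\alpha$ to $\mathbb C^p\times\{0\}$ is a fixed volume form. So $\|\alpha\|$ is bounded below.

We claim that $\mathcal M$ maps every nonzero positive covector $\alpha$ into the interior of the positive cone. Otherwise, some nonzero linear functional $F$, nonnegative on the cone, vanishes at $\mathcal M\alpha$. Take a nonzero elementary covector $\alpha_0=\bigwedge_{j=1}^p i\gamma_j\wedge\bar\gamma_j\le\alpha$. Then $F(B_*\alpha_0)=0$ on $\mathcal B$, and hence on $GL_k(\mathbb C)$ by real analyticity. So $F$ vanishes on all elementary covectors. These span, which is a contradiction. By compactness, $\mathcal M\alpha\ge c_3\|\alpha\|\omega^p$. This proves (2.5).

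*Step 3: conclusion.* By (2.5) there is $\epsilon\in(0,1)$, independent of $R$, such that
$$\frac{\widetilde R-\epsilon R^\star}{1-\epsilon}\in\mathcal R,\qquad \widetilde R+\epsilon\,dd^c(\vartheta\omega^{p-1})\in\mathcal R.$$
The pairing of $\Phi$ with each of these forms is at most $m(\Phi)$. Therefore both $\epsilon\,(m(\Phi)-\langle\Phi,R^\star\rangle)$ and $\epsilon\,\langle dd^c\Phi,\vartheta\omega^{p-1}\rangle$ are at most $m(\Phi)-\langle\Phi,\widetilde R\rangle$. Apply (2.4) and take the infimum over $R\in\mathcal R_0$. ∎

By (2.5) and (F1), normalized horizontal currents supported in $M\times\overline{N_0}$ have uniformly bounded mass on $K\times N$.

**Corollary 2.2.** *For $\Phi\in\mathcal P$ and compact $K\subset M_1$,*
$$\sum_{n\ge0}\|\mathcal L^ndd^c\Phi\|_{K\times N}\le C\Big(m(\Phi)-\lim_{n\to\infty} m(\mathcal L^n\Phi)\Big).$$
*In particular,*
$$\sum_{n\ge0}\int_{K\times N}(f^{-n})^*\omega\wedge\omega^{p-1}\wedge T^-<\infty.\tag{2.6}$$

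*Proof.* By (2.2), $\delta(\mathcal L^n\Phi)\le m(\mathcal L^n\Phi)-m(\mathcal L^{n+1}\Phi)$, so the bounds of Proposition 2.1 telescope. For (2.6) take $\Phi=\|x\|^2T^-$, for which $m(\mathcal L^n\Phi)\ge0$. ∎

We also need the following variant of (F2). We include a proof for completeness.

**Lemma 2.3.** *For every reference form $R^\star$,*
$$(f^{-n})_*(T^-\wedge R^\star)=T^-\wedge\mathcal L^{*n}R^\star\longrightarrow\mu .$$

*Proof.* The equality follows from $\mathcal LT^-=T^-$. Fix a horizontal reference form $S^\star$ and a smooth psh function $\varphi$ on $\mathbb C^k$. For $n,j\ge1$, let $A_{n,j}$ be the supremum of $\langle\mathcal L^{*n}R\wedge\mathcal L^jS,\varphi\rangle$ over $R\in\mathcal R$ and over $S$ in the horizontal analogue of $\mathcal R$. Let $I_{n,j}\le A_{n,j}$ be the value at $(R^\star,S^\star)$.

The numbers $A_{n,j}$ are bounded and nonincreasing in each index, so they have a limit as $n,j\to\infty$. Applying (2.3) in the variable $R$, and then its analogue for $f^{-1}$ in the variable $S$, gives for some $c>0$
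$$A_{n+1,j+1}\le(1-c^2)A_{n,j}+c^2I_{n,j}.$$
So $I_{n,j}$ has the same limit. By (F2) with $n=j$, this limit is $\langle\mu,\varphi\rangle$. Now let $j\to\infty$ first. Since test functions are differences of such functions $\varphi$, the lemma follows. ∎

## 3. Iterated planes have bounded ramification

For $b=(b_0,b_1)\in\mathbb C^q\times\operatorname{Hom}(\mathbb C^p,\mathbb C^q)$, let $H_b=\{(z,b_0+b_1z):z\in M\}$, and let $\xi_b$ be a constant unit $p$-vector tangent to $H_b$. Fix a smooth probability measure $\lambda$ with compact support in $\{b:b_0+b_1\overline M\subset N_0\}$. Then
$$S^\star=\int[H_b]\,d\lambda(b)$$
is a horizontal reference form.

The image $H_{n,b}=f^n(H_b)$ is a closed submanifold of $D$, contained in $M\times N_0$, of slice mass $d^n$. It carries the nowhere vanishing holomorphic tangent $p$-vector field
$$\xi_{n,b}(f^nx)={\textstyle\bigwedge^p}Df^n(x)\,\xi_b .$$
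Since $\log\|\xi_{n,b}\|$ is smooth and psh on $H_{n,b}$, we have
$$\Phi_{n,b}:=d^{-n}\log\|\xi_{n,b}\|\,[H_{n,b}]\in\mathcal P.$$
Both $m(\Phi_{n,b})$ and $m_0(\Phi_{n,b})$ are lower semicontinuous in $b$. Put
$$a_n=\int m(\Phi_{n,b})\,d\lambda,\qquad\delta_n=\int\delta(\Phi_{n,b})\,d\lambda .$$

**Lemma 3.1.** *We have $|a_n|\le Ln$ and $\sum_{n<\ell}\delta_n\le2L\ell$ for all $n$ and $\ell$.*

*Proof.* By (2.1), on $H_{n+1,b}\cap D_1$,
$$\big|\log\|\xi_{n+1,b}\|-\log\|\xi_{n,b}\|\circ f^{-1}\big|\le L.$$
With (F1), this gives $|m(\Phi_{n,b})|\le Ln$ and $m(\Phi_{n+1,b})\le m(\mathcal L\Phi_{n,b})+L$. By (2.2), $\delta_n\le a_n-a_{n+1}+L$. Sum over $n<\ell$. ∎

### Choice of a projection

Let $\mathbb G$ be the Grassmannian of $p$-planes in $\mathbb C^k$. For a $p$-dimensional submanifold $Z$, let $\widehat Z$ be the measure on $D\times\mathbb G$ obtained by pushing forward $\omega^p|_Z$ by $x\mapsto(x,T_xZ)$. Write $\mathbb E_\ell$ for the average $\frac1\ell\sum_{n<\ell}\int d\lambda(b)$.

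By (F2), $\mathbb E_\ell\,d^{-n}[H_{n,b}]\to T^-$. So, along a subsequence of the integers $\ell$,
$$\mathbb E_\ell\,d^{-n}\widehat H_{n,b}\longrightarrow\widehat T$$
for a Radon measure $\widehat T$ on $D\times\mathbb G$. All limits in $\ell$ below are taken along this subsequence. The measure $\widehat T$ determines $T^-$: for a test form $\varphi$, the number $\langle T^-,\varphi\rangle$ is the $\widehat T$-integral of $(x,P)\mapsto\varphi(x)|_P/\omega^p|_P$.

Choose $M_0\Subset U\Subset W\Subset M_1$, where $W$ is a convex domain and $U$ is the interior of a finite union of closed dyadic cubes. Consider the projections $\pi(z,w)=z-Aw$. A given $p$-plane is transverse to $\ker\pi$ for almost every matrix $A$. By Fubini's theorem we can fix $A$ such that:

- $P$ is transverse to $\ker\pi$ for $\widehat T$-almost every $(x,P)$;
- $A$ is so small that $\pi(M_0\times N)\subset U$ and $\pi^{-1}(\overline W)\cap(\mathbb C^p\times\overline N)\subset K\times\overline N$ for a compact $K\subset M_1$.

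Define $\tau(P)$ by $\pi^*(\omega_{\mathbb C^p}^p)|_P=\tau(P)\,\omega^p|_P$. The function $\tau$ is continuous, and it is positive $\widehat T$-almost everywhere.

Fix a smooth probability measure $\rho$, compactly supported in $W$, whose density is positive on a compact neighbourhood $U^+$ of $\overline U$. From now on, $R^\star$ denotes the reference form $\pi^*\rho$.

### The branch divisor

Let $H=H_{n,b}$, $\xi=\xi_{n,b}$, $\Phi=\Phi_{n,b}$ and $e=d^n$. The map $\pi:H\cap\pi^{-1}(W)\to W$ is proper, hence a branched covering. Its degree is $e$ by (F1). The holomorphic function
$$J=\pi^*(dt_1\wedge\dots\wedge dt_p)(\xi)$$
defines its ramification divisor, and $|J|^2=\tau\|\xi\|^2$. Counting points with multiplicity, put
$$\Delta(t)=\prod_{x\in H,\ \pi(x)=t}J(x),\qquad\psi=\psi_{n,b}=\frac1e\log|\Delta| .$$
The function $\Delta$ is holomorphic on $W$, and its zeros are the critical values of the covering.

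**Lemma 3.2.** *There is $C$, independent of $n$ and $b$, such that $\|dd^c\psi_{n,b}\|_{U^+}\le C(1+\delta(\Phi_{n,b}))$. Consequently $\sup_\ell\mathbb E_\ell\|dd^c\psi_{n,b}\|_{U^+}<\infty$.*

*Proof.* Let $u(t)=e^{-1}\sum_{\pi(x)=t}\log\|\xi(x)\|$, a continuous function on $W$. For every smooth probability measure $\rho'$ compactly supported in $W$, we have $\int u\,\rho'=\langle\Phi,\pi^*\rho'\rangle\le m(\Phi)$. So $u\le m(\Phi)$. As $\tau$ is bounded, $\psi\le m(\Phi)+C_0$ on $W$.

Proposition 2.1 gives $\int u\,\rho\ge m(\Phi)-C\delta(\Phi)$. Since $\frac12\log(1/\tau)\le1/\tau$, we also have
$$\int(u-\psi)\rho\le\frac1e\int_H\tau^{-1}\pi^*\rho\le\frac Ce\int_{H\cap(K\times N)}\omega^p\le C'.$$
Thus the nonpositive psh function $\psi-m(\Phi)-C_0$ has $L^1(\rho)$-norm at most $C(1+\delta(\Phi))$. Integrating by parts against a cutoff supported in $\{\rho>0\}$ and equal to $1$ on $U^+$ proves the first assertion. The second follows from Lemma 3.1. ∎

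### Counting graphs

For an open cube $Q\subset U$, let $\mathcal G_Q$ be the space of holomorphic maps $g:Q\to\overline{N_0}$. It is compact and metrizable for locally uniform convergence. We identify $g$ with its *graph* $\Gamma=\gamma(Q)$, where $\gamma(t)=(t+Ag(t),g(t))$, so that $\pi\circ\gamma=\mathrm{id}$. Distinct graphs over $Q$ contained in the manifold $H$ are distinct components of $H\cap\pi^{-1}(Q)$, so they are disjoint.

**Lemma 3.3.** *There are constants $\kappa,C$ depending only on $p$ with the following property. Suppose that $Q$ has side $r$ and that the concentric ball $Q^*$ of radius $\kappa r$ lies in $U^+$. Then $H$ contains at least*
$$e\big(1-Cr^{2-2p}\|dd^c\psi\|_{Q^*}\big)$$
*graphs over $Q$.*

*Proof.* Pick $a\in Q$ with $\Delta(a)\ne0$. Near $a$, the manifold $H$ consists of $e$ germs of graphs $g_1,\dots,g_e$. Put $r'=\kappa r/2$. For large $\kappa$ we have $\mathbb B(a,r')\Subset Q^*$. For $\theta\in\mathbb P^{p-1}$, let $\mathbb D_\theta$ be the disc of centre $a$, radius $r'$ and direction $\theta$. Let $n(\theta)$ be the number of zeros of $\Delta$ on $\mathbb D_\theta$, with multiplicity. The Crofton–Lelong formula gives, for the Fubini–Study probability measure,
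$$\int n(\theta)\,d\theta\le C\,e\,r^{2-2p}\|dd^c\psi\|_{Q^*}.\tag{3.1}$$

Almost every $\mathbb D_\theta$ avoids the singular set of the reduced hypersurface $\{\Delta=0\}$, since that set has codimension at least two. Near a smooth point of the hypersurface, the covering is a disjoint union of standard coverings $(\zeta_1,\zeta')\mapsto(\zeta_1^{s_j},\zeta')$, and $\Delta$ vanishes to order $\sum(s_j-1)$. The local monodromy therefore moves at most $\sum_{s_j\ge2}s_j\le2\sum(s_j-1)$ sheets.

The fundamental group of $\mathbb D_\theta\setminus\{\Delta=0\}$ is generated by one loop for each puncture. So all but at most $2n(\theta)$ of the germs have single-valued continuations to this punctured disc. These continuations are bounded by $C_N=\sup_N\|w\|$, and hence extend to $\mathbb D_\theta$.

Write $g_i(a+t)=\sum_jP_{i,j}(t)$ as a sum of homogeneous polynomials. Let $E_i$ be the closed set of directions whose unit vectors $t$ satisfy $\|P_{i,j}(t)\|\le C_N(r')^{-j}$ for all $j$. By Cauchy's inequalities,
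$$\sum_i(1-|E_i|)\le2\int n(\theta)\,d\theta.$$
So $|E_i|\ge1/2$ for all but at most $4\int n(\theta)\,d\theta$ indices $i$.

If $P\neq0$ is homogeneous of degree $j\geq1$, the function $j^{-1}\log(\|P\|/\max\|P\|)$ on the unit sphere descends to an $\omega_{FS}$-psh function on $\mathbb P^{p-1}$ with maximum $0$. Its $L^1$-norm is at most a constant $C_p$. Therefore, when $|E_i|\ge1/2$,
$$\max_{\|t\|=1}\|P_{i,j}(t)\|\le C_N\big(\exp(2C_p)/r'\big)^j .$$
Then $g_i$ extends to $\mathbb B(a,r'\exp(-2C_p))$, which contains $Q$ if $\kappa$ is large. Its graph stays in $H$ by analytic continuation. We conclude by (3.1). ∎

## 4. Proof of Theorem A

### The woven structure

For small dyadic $r$, let $\mathcal Q_r$ be the set of open dyadic cubes of side $r$ in $U$. For each such cube $Q$, let $\nu_{Q,n,b}$ be the measure on $\mathcal G_Q$ giving mass $d^{-n}$ to each graph contained in $H_{n,b}$. Its mass is at most $1$. It is measurable in $b$, because the relation $\Gamma\subset H_{n,b}$ is closed and has finite fibres.

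After a diagonal extraction, $\mathbb E_\ell\,\nu_{Q,n,b}$ converges to a measure $\nu_Q$ for every $Q$. Put
$$\widehat T_r=\sum_{Q\in\mathcal Q_r}\int\widehat\Gamma\,d\nu_Q(\Gamma).$$
Testing against continuous functions compactly supported over $Q$ shows that $\widehat T_r\le\widehat T$. If $Q'\subset Q$, the restriction map $\mathcal G_Q\to\mathcal G_{Q'}$ is continuous and injective, so the image of $\nu_Q$ is at most $\nu_{Q'}$. Hence $\widehat T_r$ increases as $r$ decreases.

Over $W$, the projection of $\tau\widehat T$ by $\pi$ is the volume measure $\omega^p_{\mathbb C^p}$, because this is true for each $d^{-n}\widehat H_{n,b}$. The balls $Q^*$ have bounded overlap. So Lemmas 3.2 and 3.3 give
$$\int_{\pi^{-1}(U)\times\mathbb G}\tau\,d(\widehat T-\widehat T_r)=\sum_{Q\in\mathcal Q_r}(1-\|\nu_Q\|)\operatorname{vol}(Q)\le Cr^2\sup_\ell\mathbb E_\ell\|dd^c\psi_{n,b}\|_{U^+}\le C'r^2 .$$
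Since $\tau>0$ almost everywhere for $\widehat T$, the measures $\widehat T_r$ increase to $\widehat T$ over $U$.

Subtract from each $\nu_Q$ the image of the measure of its parent cube, leaving the first generation unchanged. Let $\nu_0$ be the sum of the resulting positive measures. It is a $\sigma$-finite measure on $\bigsqcup_Q\mathcal G_Q$, and over $\pi^{-1}(U)\cap D$ we have
$$\widehat T=\int\widehat\Gamma\,d\nu_0(\Gamma),\qquad T^-=\int[\Gamma]\,d\nu_0(\Gamma).\tag{4.1}$$
This open set contains $D_v$. From $T^-=\mathcal LT^-$ we obtain, on all of $D$,
$$T^-=\frac1d\int[f(\Gamma\cap D_v)]\,d\nu_0(\Gamma).\tag{4.2}$$
So $T^-$ is woven. Since $f$ is biholomorphic, disjointness, compatibility and (1.1) pass from the graphs $\Gamma$ to the plaques $f(\Gamma\cap D_v)$. It remains to study the graphs.

### Contraction

By (4.1), almost every $\Gamma$ lies in $\operatorname{supp}T^-$. By (2.6), almost every $\Gamma$ satisfies
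$$\sum_n\int_\Gamma\|D(f^{-n}|_\Gamma)\|^2\,\omega^p<\infty .$$
Apply the mean value inequality to the derivatives of the holomorphic maps $f^{-n}\circ\gamma$ on the cube $Q$. The squares of their suprema on any compact subset of $Q$ are summable. This gives (1.1).

### Almost every two graphs are disjoint

Let $\sigma=T^-\wedge R^\star$. Let $\mathcal A$ be the set of pairs $(x,y)$ of points of $\operatorname{supp}T^-$ with $\|f^{-n}x-f^{-n}y\|\to0$. By Fatou's lemma and Lemma 2.3, for every $\varepsilon>0$,
$$(\sigma\otimes\sigma)(\mathcal A)\le(\mu\otimes\mu)\{\|x-y\|\le\varepsilon\}.$$
Since $\mu$ has no atoms, $(\sigma\otimes\sigma)(\mathcal A)=0$.

If two graphs $\Gamma,\Gamma'$ satisfy (1.1) and meet, then $\Gamma\times\Gamma'\subset\mathcal A$. On the other hand, $\sigma\ge\int R^\star|_\Gamma\,d\nu_0(\Gamma)$, and each measure $R^\star|_\Gamma$ has positive mass. Hence the pairs of graphs that meet form a $\nu_0\otimes\nu_0$-null set. Theorem A is proved. ∎

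## 5. Proof of Theorem B

For $y$ in the image of $f^n$, put
$$G_n(y)=Df^n(f^{-n}y),\qquad v_{s,n}=\log\big\|{\textstyle\bigwedge^s}G_n\big\|,\qquad\Lambda_s=\chi_1+\dots+\chi_s,$$
with $v_{0,n}=\Lambda_0=0$. The functions $v_{s,n}$ are continuous and psh. The difference $v_{s,n}-v_{s-1,n}$ is the logarithm of the $s$-th largest singular value $\varsigma_s(G_n)$.

### The exponents of $\mu$ are seen on $T^-$

**Lemma 5.1.** *For every reference form $R$ and every $s$, we have $\frac1nv_{s,n}\to\Lambda_s$ in $L^1(T^-\wedge R)$. Equivalently, $\frac1n\log\varsigma_s(G_n)\to\chi_s$ in this space for every $s$.*

*Proof.* Write $v_n=v_{s,n}$. On the compact, backward invariant set $\operatorname{supp}T^-\cap\overline{D_1}$ we have
$$|v_n|\le Ln,\qquad v_{n+j}\le v_n+v_j\circ f^{-n}.$$
The functions $w_n=(v_n-n\Lambda_s)^+$ satisfy the same subadditivity. Cutting $n$ into blocks of length $j$ and using Lemma 2.3, we get
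$$\limsup_n\frac1n\int w_n\,T^-\wedge R\le\frac1j\int w_j\,d\mu .$$
The right side tends to $0$ as $j\to\infty$, by Kingman's theorem and ergodicity. In particular, $I_n=\int v_n\,T^-\wedge R$ satisfies $\limsup I_n/n\le\Lambda_s$. It remains to show that $\liminf I_n/n\ge\Lambda_s$.

The current $\Psi_n=v_nT^-$ belongs to $\mathcal P$. By Lemma 2.3 and subadditivity,
$$m_0(\Psi_n)\ge\lim_i\langle\Psi_n,\mathcal L^{*i}R\rangle=\int v_n\,d\mu\ge n\Lambda_s .$$
Since $v_{n+1}\le L+v_n\circ f^{-1}$, (2.2) also gives $m(\Psi_{n+1})\le m_0(\Psi_n)+L$. By (2.3),
$$\max\big(n\Lambda_s,\ m(\Psi_{n+1})-L\big)\le(1-c)\,m(\Psi_n)+cI_n .$$
As $|m(\Psi_n)|\le Ln$, the second entry of the maximum yields $\limsup m(\Psi_n)/n\le\Lambda_s$. The first entry then yields $\liminf I_n/n\ge\Lambda_s$. ∎

**Proof of (1.2).** By the min–max principle, $\|G_n^{-1}|_P\|\ge\varsigma_p(G_n)^{-1}$ for every $p$-plane $P$. So (4.1) gives
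$$\int\varsigma_p(G_n)^{-2}\,d\sigma\le C\int_{K\times N}(f^{-n})^*\omega\wedge\omega^{p-1}\wedge T^-\le C'd^{-n}\|(f^n)_*(\omega\wedge T^-)\|_{M_1\times N}.$$
Jensen's inequality and Lemma 5.1 give $-2\chi_p\le\log(d^+_{p-1}/d)$. The bound for $\chi_{p+1}$ is the same statement for $f^{-1}$. The two middle inequalities in (1.2) hold by [BDR1]. ∎

### The plaques have maximal volume expansion

Let $\widehat\sigma$ be the measure $\widehat T$ multiplied by the function $(y,P)\mapsto R^\star(y)|_P/\omega^p|_P$. It is a probability measure that projects to $\sigma$. For a unit $p$-vector $\xi_P$ spanning $P$, put
$$h_j(y,P)=-\log\big\|{\textstyle\bigwedge^p}G_j(y)^{-1}\xi_P\big\|\le v_{p,j}(y).$$

**Lemma 5.2.** *We have $\frac1jh_j\to\Lambda_p$ in $L^1(\widehat\sigma)$.*

*Proof. Step 1: $\liminf a_n/n\ge\Lambda_p$.* Put $R_i=\mathcal L^{*i}R^\star$ and $F_n=\bigwedge^pDf^n$. For every $i\ge1$,
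$$a_n\ge\int\langle\Phi_{n,b},R_i\rangle\,d\lambda=\int d\lambda(b)\int_{H_b}\log\|F_n\xi_b\|\;R_{n+i}.\tag{5.1}$$
Let $\mathbf B$ be a ball containing the $b_1$-projection of $\operatorname{supp}\lambda$. For all nonzero endomorphisms $F$ of $\bigwedge^p\mathbb C^k$,
$$\int_{\mathbf B}\log\frac{\|F\|}{\|F\xi_b\|}\,db_1\le C.\tag{5.2}$$
Indeed, up to a scalar factor bounded above and below, $F\xi_b$ is a polynomial map of $b_1$ of degree at most $p$. Its supremum on $\mathbf B$ is comparable to $\|F\|$, because the $\xi_b$ span $\bigwedge^p\mathbb C^k$. So (5.2) follows from the compactness of normalized psh functions in $L^1_{\rm loc}$.

The integrand in (5.2) is nonnegative. Change variables from $(z,b_0,b_1)$ to $(x,b_1)$, where $x=(z,b_0+b_1z)$. We find that replacing $\|F_n\xi_b\|$ by $\|F_n\|$ in (5.1) increases the integral by at most $C\|R_{n+i}\|_{M_0\times N_0}$. This is bounded independently of $n$ and $i$, by (F2).

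For fixed $n$, the measures $S^\star\wedge R_{n+i}$ are supported in a fixed compact subset of the domain of $f^n$. Letting $i\to\infty$, we obtain
$$a_n\ge\int\log\|F_n\|\;S^\star\wedge T^+-C .$$
Lemma 5.1, applied to $f^{-1}$, says that $\frac1n\log\varsigma_s(Df^n)\to\chi_s$ in $L^1(S^\star\wedge T^+)$ for every $s$. So the last integral is $n\Lambda_p+o(n)$.

*Step 2.* For $y\in H_{n+j,b}$ and $P=T_yH_{n+j,b}$, we have
$$h_j(y,P)=\log\|\xi_{n+j,b}(y)\|-\log\|\xi_{n,b}(f^{-j}y)\|.$$
Hence, by Proposition 2.1,
$$d^{-n-j}\int_{H_{n+j,b}}h_j\,R^\star=\langle\Phi_{n+j,b},R^\star\rangle-\langle\Phi_{n,b},R_j\rangle\ge m(\Phi_{n+j,b})-C\delta(\Phi_{n+j,b})-m(\Phi_{n,b}).$$
Fix $j$. Integrate in $b$, sum over $0\le n<\ell-j$, divide by $\ell$, and let $\ell\to\infty$. The sets $H_{n+j,b}\cap\operatorname{supp}R^\star$ lie in a fixed compact subset of the image of $f^j$, over which $h_j$ is continuous. So the left side tends to $\int h_j\,d\widehat\sigma$. On the right, the differences $a_{n+j}-a_n$ telescope. By Lemma 3.1 and Step 1,
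$$\int h_j\,d\widehat\sigma\ge\liminf_{\ell}\frac{a_{\ell-j}+\dots+a_{\ell-1}}{\ell}-2LC\ge j\Lambda_p-2LC .$$
Together with $h_j\le v_{p,j}$ and Lemma 5.1, this proves the lemma. ∎

### No two plaques cross

Let $\Pi_P$ be the orthogonal projection onto $P^\perp$, and put
$$\alpha_j(y,P)=\|G_j(y)^{-1}|_P\|,\qquad\beta_j(y,P)=\|\Pi_PG_j(y)\|.$$
We claim that
$$\log\alpha_j\le v_{p-1,j}-h_j,\qquad\log\beta_j\le v_{p+1,j}-h_j.\tag{5.3}$$
Let $E=G_j^{-1}P$. The product of the singular values of $G_j|_E$ is $\exp h_j$, and the smallest one is $1/\alpha_j$. This gives the first inequality. The second follows from the identity $\|\bigwedge^{p+1}G_j(\xi_E\wedge v)\|=\exp(h_j)\,\|\Pi_PG_jv\|$.

By (5.3) and Lemmas 5.1 and 5.2, the functions
$$\epsilon_j=\Big(\tfrac1j\log\alpha_j+\chi_p\Big)^++\Big(\tfrac1j\log\beta_j-\chi_{p+1}\Big)^+$$
tend to $0$ in $L^1(\widehat\sigma)$. Fix an infinite set $\mathcal J\subset\mathbb N$ along which their integrals are summable. By (4.1), $\nu_0$-almost every graph $\Gamma=\gamma(Q)$ lies in $\operatorname{supp}T^-$ and satisfies
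$$\int_Q\epsilon_j\big(\gamma(t),T_{\gamma(t)}\Gamma\big)\,dt\longrightarrow0\qquad(j\in\mathcal J).$$
Call such graphs *good*.

Along a graph $\Gamma$ given by $g\in\mathcal G_Q$, the quantities $\alpha_j$ and $\beta_j$ are comparable to the norms of the holomorphic matrices
$$D(f^{-j}\circ\gamma)(t)\qquad\text{and}\qquad\big(dw-Dg(t)\circ\pi\big)\circ G_j(\gamma(t)),$$
respectively. The constants are independent of $j$ and locally uniform in $t$. The logarithms of these norms are psh. The submean inequality therefore gives, **locally uniformly on every good graph**,
$$\alpha_j\le\exp\big(-j\chi_p+o(j)\big),\qquad\beta_j\le\exp\big(j\chi_{p+1}+o(j)\big)\qquad(j\in\mathcal J).\tag{5.4}$$

Now assume $\chi_p>\chi_{p+1}$. Suppose that two good graphs $\Gamma_1,\Gamma_2$ meet at $y=\gamma_1(t_0)=\gamma_2(t_0)$ but have different germs there. Then there are $u\in\mathbb C^p$, $s\ge1$ and $v\ne0$ such that
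$$\gamma_2(t_0+\zeta u)-\gamma_1(t_0+\zeta u)=\zeta^sv+O(\zeta^{s+1}).$$
Since $\pi\circ\gamma_1=\pi\circ\gamma_2$, we have $v\in\ker\pi$. So $v\notin P:=T_y\Gamma_1$. For each $j$,
$$f^{-j}\gamma_2(t_0+\zeta u)-f^{-j}\gamma_1(t_0+\zeta u)=\zeta^s\,G_j(y)^{-1}v+O(\zeta^{s+1}).$$
The left side is holomorphic on a disc independent of $j$ and vanishes at $0$. By the first bound in (5.4), it is at most $\exp(-j\chi_p+o(j))$ on a fixed smaller disc, for $j\in\mathcal J$. Cauchy's inequality gives the same bound for $\|G_j(y)^{-1}v\|$. The second bound in (5.4) now yields
$$0<\|\Pi_Pv\|\le\beta_j(y,P)\,\|G_j(y)^{-1}v\|\le\exp\big(j(\chi_{p+1}-\chi_p)+o(j)\big)\longrightarrow0,$$
which is a contradiction.

So any two good graphs are compatible. By (4.2), $T^-$ is strongly laminar. The hypothesis $\chi_p>\chi_{p+1}$ is unchanged when $f$ is replaced by $f^{-1}$, so $T^+$ is strongly laminar too. The remaining assertions of Theorem B follow from (1.2). ∎

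**Remark.** When $\chi_p>\chi_{p+1}$, the proof shows that each $\nu_Q$ is carried by pairwise disjoint graphs. The domain $M_0$ can be taken arbitrarily large in $M$. So on every $M'\times N$ with $M'\Subset M$, the current $T^-$ is an increasing limit of currents which, over each cube of a grid, are integrals of disjoint graphs. This is the structure familiar in dimension two.

## 6. Proof of Theorem C

The implication (1)⇒(2) is [BDR2, Theorem 4.1]. Property (2) gives
$$|\langle T^+,\Phi_1-\Phi_2\rangle|\le C\|\Phi_1-\Phi_2\|_{-l}^\alpha$$
on each family of horizontal currents with $dd^c\Phi\ge0$ and $\|dd^c\Phi\|$ bounded [BDR2, Definition 3.3]. The seminorm $\|\cdot\|_{-l}$ is dual to a $\mathcal C^l$-norm, so it is dominated by the mass. Taking $\Phi_2=0$ gives (3).

Assume (3). Choose convex domains $M_1\Subset M_2\Subset M_3\Subset M$ and $N''\Subset N_0$ such that $D_h$ is horizontal in $M\times N''$. We use the following result [DNS, Theorem 2.7]:

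> If $\Theta$ is a horizontal positive closed current of bidimension $(p-1,p-1)$ on $M_3\times N''$, there is a horizontal negative $L^1$ form $\Phi$ on $M_2\times N_0$ with $dd^c\Phi=\Theta$ and $\|\Phi\|\le C\|\Theta\|$, where $C$ is independent of $\Theta$.

Let $S$ be a horizontal positive closed current of bidimension $(p-1,p-1)$ on $D_1$, and write $|S|=\|S\|_{M_0\times N}$. By properness,
$$\|\mathcal LS\|_{M_3\times N}\le C|S|.\tag{6.1}$$
Apply the quoted result to $\Theta=\mathcal LS$, and let $\Phi_\varepsilon$ be a regularization of $\Phi$ by convolution. For small $\varepsilon$, the form $\Phi_\varepsilon$ belongs to $\mathcal P$ and $m(\Phi_\varepsilon)\le0$. The masses of $\Phi_\varepsilon$ and $dd^c\Phi_\varepsilon$ on $D_1$ are at most $C|S|$. By (F2) and (3), for every $n$,
$$m(\mathcal L^n\Phi_\varepsilon)\ge\lim_i\langle\Phi_\varepsilon,\mathcal L^{*(n+i)}R^\star\rangle=\langle T^+,\Phi_\varepsilon\rangle\ge-C|S|.$$
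Corollary 2.2 gives $\sum_n|\mathcal L^ndd^c\Phi_\varepsilon|\le C|S|$. Mass on an open set is lower semicontinuous, so letting $\varepsilon\to0$ yields
$$\Sigma(S):=\sum_{n\ge0}|\mathcal L^nS|\le C'|S|,$$
with $C'>1$ independent of $S$. Hence
$$\Sigma(\mathcal LS)=\Sigma(S)-|S|\le(1-1/C')\,\Sigma(S).$$
Iterating and using (6.1), we obtain $\|\mathcal L^{n+1}S\|_{M_1\times N}\le C(1-1/C')^n|S|$ for all $S$ and $n$. Therefore $d_{p-1}^+\le(1-1/C')\,d<d$. ∎
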